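# A monotone symplectic manifold has at most one toric structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** McDuff asked in 2010 whether a monotone symplectic manifold can carry two inequivalent toric structures. We prove that it cannot, in any dimension. More precisely, every symplectic deformation equivalence between toric Fano manifolds acts on cohomology as a toric isomorphism does. For an arbitrary Delzant polytope, we show that the configuration of normals to the facets nearest its centre is a symplectic invariant. We also show that symplectomorphic Fano toric complete intersections of index at least two are deformation equivalent.

## 1. Introduction

A *toric structure* on a closed connected symplectic manifold $(M^{2n},\omega)$ is an effective Hamiltonian action of an $n$-torus. Two toric structures are *equivalent* if their tori are conjugate in $\mathrm{Symp}(M,\omega)$. By Delzant [D], this happens exactly when their moment polytopes differ by $GL_n(\mathbb Z)$ and a translation.

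One symplectic manifold can have many toric structures. For example, $S^2\times S^2$ with areas $1$ and $\lambda\ge1$ has $\lceil\lambda\rceil$ of them [K]. The number is always finite, by Karshon–Kessler–Pinsonnault [KKP] in dimension four and by Borisov and McDuff [M] in general. Recall that $\omega$ is *monotone* if $[\omega]$ is a positive multiple of $c_1$.

**Question** (McDuff [M, Question 1.11]). Is there a monotone toric manifold with more than one toric structure?

### Previous results

Uniqueness was known for:

- products of two projective spaces (McDuff [M]);
- projective-space bundles over projective spaces (Fanoe [F]);
- Bott manifolds (Cho–Lee–Masuda–Park [CLMP]);
- complex dimension at most four, or nearly maximal Picard number (Higashitani–Kurimoto–Masuda [HKM]).

These proofs analyse the cohomology ring family by family. For general toric manifolds, that ring is now known not to determine the manifold [FGIL]. I know of no earlier answer to the question in general. (A recent preprint of Tausik [T] also concerns Gromov–Witten invariants and symplectic deformations of toric varieties. I have not been able to consult its text.)

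### New results

**Theorem 1.** *Let $(M^{2n},\omega)$ be a closed connected monotone symplectic manifold. Any two $n$-tori in $\mathrm{Ham}(M,\omega)$ are conjugate by a symplectomorphism that acts trivially on $H^*(M;\mathbb Z)$.*

This answers McDuff's question. The example of $S^2\times S^2$ shows that uniqueness can fail arbitrarily close to a monotone form.

Call a diffeomorphism $f:(X,\omega)\to(X',\omega')$ a *symplectic deformation equivalence* if $f^*\omega'$ is joined to $\omega$ by a path of symplectic forms. Theorem 1 follows from a stronger statement.

**Theorem 2.** *Let $X,X'$ be symplectic toric manifolds whose underlying toric varieties are Fano, and let $f:X\to X'$ be a symplectic deformation equivalence. Then there is an isomorphism of toric varieties $g:X\to X'$ with $g^*=f^*$ on integral cohomology. If $f^*[\omega']=[\omega]$, then $g$ can be taken to be a symplectomorphism intertwining the two tori.*

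The next result needs no positivity assumption. Write a Delzant polytope as
$$\Delta=\{u\in\mathbb R^n:\ \ell_i(u):=\langle u,v_i\rangle+\lambda_i\ge0,\ \ i=1,\dots,m\},$$
with one inequality for each facet and with $v_i\in\mathbb Z^n$ primitive. Let $X_\Delta$ be the corresponding symplectic toric manifold, and put
$$r(\Delta)=\max_u\min_i\ell_i(u)>0 .$$
The set where the maximum is attained is the *core* of $\Delta$, as in polyhedral adjunction theory [DHNP]. Let $C(\Delta)$ be the set of indices $i$ such that $\ell_i\equiv r(\Delta)$ on the core. In the monotone case $C(\Delta)$ contains every index.

**Theorem 3.** *If $X_\Delta$ and $X_{\Delta'}$ are symplectomorphic, then $r(\Delta)=r(\Delta')$. Moreover, there is a bijection $\sigma:C(\Delta)\to C(\Delta')$ such that $v_i\mapsto v'_{\sigma(i)}$ extends to an isomorphism between the groups generated by these normals.*

Let $\Delta_0$ be a monotone polytope, normalised so that all $\lambda_i=1$. A *truncation* of $\Delta_0$ is a Delzant polytope obtained by adding inequalities $\langle u,w_j\rangle+\mu_j\ge0$, with $w_j$ primitive and $\mu_j>1$, without making any original inequality redundant. Any sequence of sufficiently small toric blow-ups gives a truncation. Blow-ups often have several toric structures [M], and Theorem 3 constrains all of them.

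**Corollary 4.** *Let $\Delta$ be a truncation of $\Delta_0$, and let $X_{\Delta'}$ be symplectomorphic to $X_\Delta$.*

*(a) If $\operatorname{vol}\Delta>\frac12\operatorname{vol}\Delta_0$, then $\Delta'$ is equivalent to a truncation of $\Delta_0$.*

*(b) If $n\geq 2$ and $\Delta$ is a blow-up of size $\varepsilon<1$ at a vertex of $\Delta_0$, then $\Delta'$ is equivalent to the blow-up of size $\varepsilon$ at some vertex of $\Delta_0$.*

The method also applies beyond toric manifolds. By a *Fano toric complete intersection* we mean a connected transverse intersection $Y$ of divisors in nonzero nef classes $E_1,\dots,E_s$ on a smooth projective toric variety $X$, subject to two conditions:

- the class $\theta=c_1(X)-\sum E_j$ is ample;
- the map $H_2(Y;\mathbb Z)\to H_2(X;\mathbb Z)$ is an isomorphism.

The second condition is automatic if the $E_j$ are ample and $\dim Y\ge3$. We give $Y$ a Kähler form in the class $c_1(Y)$. The *index* of $Y$ is the divisibility of $c_1(Y)$.

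**Theorem 5.** *Two Fano toric complete intersections of index at least two are symplectomorphic if and only if they are deformation equivalent through Fano manifolds.*

### The idea

The strategy resembles that of Boyer and Pati [BP], who study toric contact structures on $S^3$-bundles over $S^2$. They present each structure as a reduction of a linear action. They then read information about the weights of that action from a holomorphic-curve invariant defined without reference to the torus. In their setting, contact homology detects a sum of two weights.

For closed toric manifolds we use the coefficients of the quantum period, keeping each homology class separate, and we recover *all* the weights. These coefficients are computed by Givental's mirror theorem [G1]. The expectation that quantum periods distinguish Fano manifolds comes from [CCGGK]. No result of [BP] is used in the proofs.

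## 2. Preliminaries

### Toric manifolds

The following facts are standard [D, CLS]. The manifold $X=X_\Delta$ is a smooth projective toric variety, and $\omega$ is Kähler. The classes $D_1,\dots,D_m\in H^2(X;\mathbb Z)$ of the toric divisors generate the cohomology ring, and
$$c_1=\sum_i D_i,\qquad [\omega]=\sum_i\ell_i(u)D_i\quad\text{for every }u\in\mathbb R^n. \tag{1}$$
There is an exact sequence
$$0\to H_2(X;\mathbb Z)\xrightarrow{\ d\mapsto(D_i\cdot d)\ }\mathbb Z^m\xrightarrow{\ e_i\mapsto v_i\ }\mathbb Z^n\to0 . \tag{2}$$
Delzant's construction presents $X$ as the Kähler quotient of $\mathbb C^m$, at level $[\omega]$, by the torus $H_2(X;\mathbb R/\mathbb Z)$ acting with weights $D_1,\dots,D_m$. Replacing $[\omega]$ by another Kähler class gives the same toric variety.

Let $\mathcal E$ be the set of integral classes in the Mori cone, and put
$$\mathcal R=\{d\in H_2(X;\mathbb Z): D_i\cdot d\ge0\text{ for all }i\}.$$
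By (2), $\mathcal R$ is the monoid of nonnegative relations among the $v_i$. We use three properties of it.

- Since $\Delta$ is bounded, some $d\in\mathcal R$ has all $D_i\cdot d>0$. Hence $\mathcal R$ generates $H_2(X;\mathbb Z)$, and each $D_i$ is nonzero.
- Since no $v_i$ is zero, no $d\in\mathcal R$ has $c_1\cdot d=1$.
- Every nef class is a nonnegative combination of the $D_i$, so $\mathcal R\subset\mathcal E$.

### Point invariants

For a smooth projective variety $X$ and $d\in H_2(X;\mathbb Z)$ with $c_1\cdot d\ge2$, define the genus-zero descendant invariant
$$P_X(d)=\langle\psi^{c_1\cdot d-2}\,\mathrm{pt}\rangle_{0,1,d}.$$
Set $P_X(0)=1$, and set $P_X(d)=0$ for all other $d$.

The $J$-function at the origin is $J=\sum_dQ^dJ_d$, where $J_0=1$ and
$$\int_XJ_d\cup b=\Big\langle\frac{b}{z(z-\psi)}\Big\rangle_{0,1,d}\qquad(d\ne0).$$
By the dimension formula, the $H^0$-component of $J_d$ is $P_X(d)z^{-c_1\cdot d}$.

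**Lemma 6.** *Let $f:(X,\omega)\to(X',\omega')$ be a symplectic deformation equivalence between smooth projective varieties with Kähler forms. Then $f^*c_1(X')=c_1(X)$, and $P_{X'}(f_*d)=P_X(d)$ for all $d$.*

*Proof.* This is standard, but we include the reduction to invariants without descendants. Identify homology and cohomology using $f$. Chern classes and three-point Gromov–Witten invariants are symplectic deformation invariants, and the symplectic Gromov–Witten invariants agree with the algebraic ones [LT, S].

For $p\in H^2(X)$, define operators on even cohomology by
$$\int_X A_e(p)a\cup b=\langle p,a,b\rangle_{0,3,e},\qquad \int_X L_da\cup b=\Big\langle a,\frac b{z-\psi}\Big\rangle_{0,2,d}\quad(d\neq0),$$
and put $L_0=\mathrm{id}$. The string equation gives $J_d=L_d1$. The divisor equation and the topological recursion relation [CK, Chapter 10] give
$$z(p\cdot d)L_d+[\,p\,\cup\,,L_d\,]=\sum_{e\ne0}L_{d-e}A_e(p). \tag{3}$$
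For $d$ not torsion, choose $p$ with $p\cdot d\ne0$. Taking the commutator with $p\,\cup$ is a nilpotent operation, so the right side of (3) determines $L_d$. For nonzero torsion $d$ we have $L_d=0$.

The operators $A_e(p)$ are the same for $X$ and $X'$. If $e\ne0$ and $A_e(p)\ne0$, then $e$ is effective on both varieties. Hence $\omega(e),\omega'(e)\ge\delta$ for a fixed $\delta>0$.

Put $h(d)=\max(\omega(d),\omega'(d))$. If $h(d)<0$, then $L_d=L'_d=0$. Each nonzero term on the right of (3) has $h(d-e)\le h(d)-\delta$. Induction on $\lfloor h(d)/\delta\rfloor$ now gives $L_d=L'_d$ for all $d$. ∎

## 3. Recovering weights from factorials

**Lemma 7.** *Let $\Lambda$ be a lattice, and let $S\subset\Lambda$ be a submonoid that spans $\Lambda\otimes\mathbb Q$. Let $\beta_1,\dots,\beta_k:\Lambda\to\mathbb Z$ be distinct nonzero linear forms that are nonnegative on $S$. If integers $n_j$ satisfy*
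$$\prod_j\big(\beta_j(d)!\big)^{n_j}=1\qquad\text{for all }d\in S,$$
*then all $n_j$ are zero.*

*Proof.* Discard the indices with $n_j=0$, and suppose that some index remains. Choose a basis of $\Lambda\otimes\mathbb Q$ contained in $S$, and let $e$ be the sum of its elements. Then $\beta_j(e)\ge1$ for every $j$. Dividing the identity at $d+e$ by the identity at $d$ gives
$$\prod_j\ \prod_{t=1}^{\beta_j(e)}\big(\beta_j(d)+t\big)^{n_j}=1\qquad(d\in S).$$
Since $S$ is Zariski dense in $\Lambda\otimes\mathbb Q$, this is an identity of rational functions.

Choose $j$ with $\beta_j(e)$ maximal. By unique factorisation, the factor $\beta_j+1$ is proportional to some factor $\beta_i+t$ with $(i,t)\ne(j,1)$. Comparing constant terms gives $\beta_i=t\beta_j$. Maximality forces $t=1$, and then distinctness forces $i=j$. This is a contradiction. ∎

In particular, a finite list of nonzero integral forms that are nonnegative on $S$ is determined, with multiplicities, by the function $d\mapsto\prod_j\beta_j(d)!$ on $S$.

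## 4. Proofs of Theorems 1 and 2

For a smooth toric Fano variety, Givental's mirror theorem [G1] (see also [CCGK, Section C]) gives
$$P_X(d)=\begin{cases}\displaystyle\prod_{i=1}^m\frac1{(D_i\cdot d)!}&\text{if }d\in\mathcal R,\\[2mm]0&\text{if }d\notin\mathcal R.\end{cases} \tag{4}$$
This is also the Fano case of Proposition 8 below.

*Proof of Theorem 2.* Identify the homology and cohomology of $X$ and $X'$ using $f$. By Lemma 6, $P_X=P_{X'}$. Comparing supports in (4) gives $\mathcal R=\mathcal R'$. Comparing values gives
$$\prod_i(D_i\cdot d)!=\prod_j(D'_j\cdot d)!\qquad(d\in\mathcal R).$$
By Lemma 7, there is a bijection $\sigma$ with $f^*D'_{\sigma(i)}=D_i$ for all $i$.

The coordinate permutation $\sigma$ of $\mathbb C^m$ therefore intertwines the two linear actions in Delzant's construction. It also matches the levels $c_1(X)$ and $c_1(X')$, which are Kähler classes because both varieties are Fano. So it descends to an isomorphism of toric varieties $g:X\to X'$ with $g^*D'_{\sigma(i)}=D_i$. These classes generate cohomology, so $g^*=f^*$.

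If $f^*[\omega']=[\omega]$, take the quotients at the levels $[\omega]$ and $[\omega']$ instead. The permutation then descends to an isomorphism of Kähler quotients that intertwines the residual torus actions. ∎

*Proof of Theorem 1.* Let $T,T'$ be the two tori. Delzant's theorem gives symplectomorphisms $h:M\to X_\Delta$ and $h':M\to X_{\Delta'}$ carrying $T$ and $T'$ to the standard tori. By monotonicity, $c_1$ is a Kähler class on both varieties, so both are Fano.

Apply Theorem 2 to $f=h'h^{-1}$, and let $g$ be the resulting symplectomorphism. Then $\phi=h'^{-1}gh$ is a symplectomorphism of $M$ with $\phi T\phi^{-1}=T'$. It acts trivially on cohomology because $g^*=f^*$. ∎

## 5. Arbitrary toric manifolds

Formula (4) can fail without the Fano condition, for example on the Hirzebruch surface $\mathbb F_2$. We first locate the classes where it can fail. Put
$$\mathcal B=\{e\in\mathcal E\setminus\{0\}:c_1\cdot e\le0\}.$$
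This set is closed under addition, and it is empty when $X$ is Fano.

**Proposition 8.** *On any smooth projective toric variety, formula (4) holds for every $d\notin\mathcal R+\mathcal B$.*

We use two published results about Givental's Lagrangian cone $\mathcal L$, with the sign of $z$ reversed relative to [G2]. By its definition as a graph, $\mathcal L$ has exactly one point of the form $z+O(z^{-1})$, namely $zJ$.

**Mirror theorem** ([B, CCIT]; no positivity is assumed). The series $z\sum_{d\in\mathcal E}Q^dI_d$ lies on $\mathcal L$, where
$$I_d=\prod_{i=1}^m\frac{\prod_{k\le0}(D_i+kz)}{\prod_{k\le D_i\cdot d}(D_i+kz)} .$$

**Reconstruction theorem** ([G2, Theorem 1], which credits earlier versions to Iritani and to Ciocan-Fontanine and Kim). Let $p=(p_a)$ be a nef basis of $H^2(X)$, and write $p+zd$ for $(p_a+z\,p_a\cdot d)_a$. Let $\Phi_\alpha$ be polynomials in $p$, with $\Phi_0=1$. Take series
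$$\tau_\alpha=\sum_{e\in\mathcal E\setminus0}\tau_{\alpha,e}Q^e,\qquad \gamma_\alpha=\delta_{\alpha0}+\sum_{e\in\mathcal E\setminus0}\gamma_{\alpha,e}(z)Q^e,$$
with $\tau_{\alpha,e}\in\mathbb Q$ and $\gamma_{\alpha,e}\in\mathbb Q[z]$. Then $zK$ lies on $\mathcal L$, where
$$K=\sum_{d\in\mathcal E}Q^dI_d\,\exp\Big(\frac1z\sum_\alpha\tau_\alpha\Phi_\alpha(p+zd)\Big)\sum_\alpha \gamma_\alpha\Phi_\alpha(p+zd). \tag{5}$$

*Proof of Proposition 8.* Choose the $\Phi_\alpha$ to be homogeneous and to represent a basis of $H^*(X;\mathbb Q)$. Set $\deg z=\deg p_a=1$ and $\deg Q^d=c_1\cdot d$. Then each $Q^dI_d$ has degree zero.

*Step 1: we arrange that $K=J$.* Only finitely many classes in $\mathcal E$ have area below a given bound, so we may induct on the area $\omega(e)$. For $e\ne0$, the coefficient of $Q^e$ in (5) is
$$\sum_\alpha\big(\tau_{\alpha,e}z^{-1}+\gamma_{\alpha,e}(z)\big)\Phi_\alpha(p)+K'_e .$$
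Here $K'_e\in H^*(X)[z,z^{-1}]$ depends only on the coefficients indexed by classes of smaller area. There is a unique choice of $\tau_{\alpha,e}$ and $\gamma_{\alpha,e}$ that cancels all powers $z^k$ with $k\ge-1$. With these choices $K=1+O(z^{-2})$, so $K=J$.

Inductively, $Q^eK'_e$ has degree zero, so the choices are homogeneous:
$$\deg\tau_\alpha=1-\deg\Phi_\alpha,\qquad\deg \gamma_\alpha=-\deg\Phi_\alpha .$$
No negative power of $z$ occurs in these series. Hence, if $Q^e$ with $e\neq0$ occurs in some $\gamma_\alpha$, or in some $\tau_\alpha$ with $\alpha\ne0$, then $e\in\mathcal B$. If $Q^e$ occurs in $\tau_0$, then $c_1\cdot e=1$.

*Step 2: we take the $H^0$-component.* If $D_i\cdot d<0$ for some $i$, then $I_d$ is divisible by $D_i$, so its $H^0$-component is zero. For $d\in\mathcal R$, that component is $z^{-c_1\cdot d}/\prod_i(D_i\cdot d)!$. Setting $z=1$ and using Step 1, we obtain
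$$\sum_dP_X(d)Q^d=\exp(\tau_0)\,(F+G),\qquad F=\sum_{d\in\mathcal R}\frac{Q^d}{\prod_i(D_i\cdot d)!}, \tag{6}$$
where $G$ is supported on $\mathcal R+\mathcal B$. The constant term of $F+G$ is $1$.

*Step 3: $\tau_0$ is supported on $\mathcal R+\mathcal B$.* Suppose not, and choose $e\notin\mathcal R+\mathcal B$ of least area with $\tau_{0,e}\ne0$. Since $c_1\cdot e=1$, we also have $e\notin\mathcal R$. So $e$ lies outside the monoid $\mathcal R\cup(\mathcal R+\mathcal B)$.

This monoid contains every exponent of $F+G$, and every exponent of $\tau_0$ of area less than $\omega(e)$. The coefficient of $Q^e$ on the right of (6) is therefore exactly $\tau_{0,e}$. On the left it is $P_X(e)$, which vanishes because $c_1\cdot e=1$. This is a contradiction.

It follows that $\exp(\tau_0)(F+G)-F$ is supported on $\mathcal R+\mathcal B$, as required. ∎

*Proof of Theorem 3.* Write $X=X_\Delta$, $r=r(\Delta)$ and $C=C(\Delta)$. By convexity, the core contains a point $u_0$ with $\ell_j(u_0)>r$ for all $j\notin C$. Maximality of $r$ then shows that $C\ne\emptyset$. Put
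$$\Lambda=\{d\in H_2(X;\mathbb Z):D_j\cdot d=0\text{ for all }j\notin C\},\qquad S=\Lambda\cap\mathcal R .$$

We claim that there is a relation $\sum_{i\in C}a_iv_i=0$ with all $a_i$ positive integers. Otherwise, Stiemke's form of the Farkas lemma gives $w$ such that $\langle w,v_i\rangle\ge0$ for all $i\in C$, with at least one strict inequality. For small $t>0$, the point $u_0+tw$ then lies in the core, and some $\ell_i$ with $i\in C$ exceeds $r$ there. This contradicts the definition of $C$.

By the claim, $S$ is nonzero and generates $\Lambda$, and $D_i|_\Lambda\ne0$ for every $i\in C$.

By (1),
$$\nu:=[\omega]-rc_1=\sum_{j\notin C}\big(\ell_j(u_0)-r\big)D_j .$$
Thus $\nu\ge0$ on $\mathcal R$, with equality exactly on $S$. For $e\in\mathcal B$ we have $\nu(e)\ge\omega(e)>0$. Hence $\nu>0$ on $\mathcal R+\mathcal B$, and Proposition 8 applies to every $d$ with $\nu(d)\le0$. It gives
$$r=\min\Big\{\frac{\omega(d)}{c_1\cdot d}:\ d\ne0,\ P_X(d)\ne0\Big\},\qquad S=\{d:\ P_X(d)\ne0,\ \nu(d)=0\},$$
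and
$$P_X(d)=\prod_{i\in C}\frac1{(D_i\cdot d)!}\qquad(d\in S).$$

By Lemma 6, a symplectomorphism therefore preserves $r$, $S$, $\Lambda$ and this product of factorials. Lemma 7 gives a bijection $\sigma:C(\Delta)\to C(\Delta')$ with $D_i|_\Lambda=D'_{\sigma(i)}|_\Lambda$.

Finally, by (2), the group generated by $\{v_i\}_{i\in C}$ is the cokernel of $(D_i)_{i\in C}:\Lambda\to\mathbb Z^C$, and $v_i$ is the image of $e_i$. The same holds for $\Delta'$. So $\sigma$ induces the required isomorphism. ∎

*Proof of Corollary 4.* (a) The normals of $\Delta_0$ positively span $\mathbb R^n$. Hence $r(\Delta)=1$, the core of $\Delta$ is $\{0\}$, and $C(\Delta)$ indexes the facets of $\Delta_0$. These normals generate $\mathbb Z^n$.

By Theorem 3, the normals indexed by $C(\Delta')$ are their images under an integer matrix $A$ with $\det A\ne0$. In particular, the core of $\Delta'$ is a point, which we translate to $0$. The inequalities indexed by $C(\Delta')$ then define $(A^{\mathsf T})^{-1}\Delta_0$, and all the other inequalities have constant term greater than $1$. Therefore
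$$\tfrac12\operatorname{vol}\Delta_0<\operatorname{vol}\Delta=\operatorname{vol}\Delta'\le\frac{\operatorname{vol}\Delta_0}{|\det A|}.$$
So $A\in GL_n(\mathbb Z)$, and $A^{\mathsf T}\Delta'$ is a truncation of $\Delta_0$.

(b) The blow-up removes volume less than $1/n!$. Since $\Delta_0$ is a lattice polytope with an interior lattice point, its volume is at least $(n+1)/n!$. By (a), we may assume that $\Delta'$ is a truncation of $\Delta_0$. Comparing second Betti numbers shows that it has exactly one extra facet, say $\langle u,w\rangle+\mu=0$. Let $Z$ be the corresponding divisor.

Let $E$ be the exceptional class of $X_\Delta$. Computing $[\omega]-c_1$ from each polytope gives
$$(n-1-\varepsilon)E=(\mu-1)[Z].$$
Toric divisor classes are primitive, by (2), because each normal is an integral combination of the others. Hence $[Z]=E$ and $\mu=n-\varepsilon$.

Restriction of cohomology to a toric divisor is surjective. By Poincaré duality, its kernel is the annihilator of the divisor class. Thus $Z$ and the exceptional $\mathbb{CP}^{n-1}$ have the same cohomology ring, as quotients of $H^*(X_\Delta)$. In this ring $E$ generates $H^2$, and $[\omega]=-\varepsilon E$. So the extra facet is a simplex, and $Z\cong\mathbb{CP}^{n-1}$ has normal bundle $\mathcal O(-1)$.

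Let $V$ index the $n$ facets adjacent to this simplex. Applying (2) to a line in $Z$ gives $w=\sum_{i\in V}v_i$. The extra inequality is therefore $\sum_{i\in V}\ell_i\ge\varepsilon$.

It remains to see that the facets in $V$ meet at a vertex of $\Delta_0$. Any $n-1$ of them meet in an edge of $\Delta_0$, on which the remaining function $\ell_i$ takes the value $\varepsilon<1$. This function is a nonnegative integer at both endpoints of the edge, so it vanishes at one of them. ∎

## 6. Complete intersections

*Proof of Theorem 5.* By Moser's theorem, the fibres of a smooth connected family of Fano manifolds are symplectomorphic for their anticanonical Kähler forms. This proves one direction.

Conversely, let $Y\subset X$ and $Y'\subset X'$ be symplectomorphic. Use the inclusions and the symplectomorphism to identify all four second homology groups. Then $\theta=\theta'$.

Givental's theorem for complete intersections [G1] (see also [CCGK, Section D]) states that
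$$\sum_dP_Y(d)Q^d=\exp(-F_1)\,F,\qquad F=\sum_{d\in\mathcal R}\frac{\prod_j(E_j\cdot d)!}{\prod_i(D_i\cdot d)!}\,Q^d,$$
where $F_1$ is the part of $F$ with $\theta\cdot d=1$. The index is at least two, so $F_1=0$. The same holds for $Y'$.

By Lemma 6, $\mathcal R=\mathcal R'$, and the two ratios of factorials agree on this monoid. Cancel common entries from the lists $D=(D_i)$ and $E=(E_j)$, obtaining lists $\bar D,\bar E$ with no common entry. By Lemma 7, these reduced lists are the same for $Y$ and $Y'$, up to order.

We now realise the cancellation geometrically. Grade $R=\mathbb C[x_1,\dots,x_m]$ by $\deg x_i=D_i$. Some class is positive on all the $D_i$, so $R_0=\mathbb C$ and every graded piece is finite-dimensional. Let $\mathcal F(D,E)=\prod_jR_{E_j}$ be the space of defining equations. The zero scheme in $X$ of $\mathbf f\in\mathcal F(D,E)$ is
$$Y_{\mathbf f}=\operatorname{Proj}\bigoplus_{k\ge0}\big(R/(\mathbf f)\big)_{k\theta}.$$
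It depends only on $\theta$ and on the graded algebra $R/(\mathbf f)$.

Suppose that $D_i=E_j$. Since $R_0=\mathbb C$, we can write $f_j=cx_i-h$, where $c$ is a constant and $h$ does not involve $x_i$. On the open set $c\ne0$, substitute $x_i=h/c$ in the other equations. This does not change the graded quotient algebra. It defines a morphism from that open set to $\mathcal F(D\setminus D_i,E\setminus E_j)$, which is surjective, as one sees by taking $f_j=x_i$.

Repeating this step gives dominant rational maps
$$\mathcal F(D,E)\dashrightarrow\mathcal F(\bar D,\bar E)\dashleftarrow\mathcal F(D',E')$$
that preserve the graded quotient algebras.

The transverse systems of equations form nonempty Zariski open sets $U\subset\mathcal F(D,E)$ and $U'\subset\mathcal F(D',E')$. These sets are connected, and they parametrise smooth families of Fano manifolds containing $Y$ and $Y'$ respectively. By Chevalley's theorem, their images both contain dense open subsets of the vector space $\mathcal F(\bar D,\bar E)$, so the images meet. Hence some member of the first family is isomorphic to some member of the second. ∎

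**Remark.** Cho, Lee, Masuda and Park [CLMP] proposed to answer McDuff's question by showing that the cohomology ring and $c_1$ determine a toric Fano manifold. Our proof uses Gromov–Witten invariants and does not settle that conjecture.
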